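\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb}

\title{The optimal order of stability in the Orlicz-Petty projection inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ko}{\mathcal{K}^n_o}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\theend}{\mbox{}\hfill Q.E.D.\par\medskip}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\maketitle

\begin{abstract}
We prove stability estimates of optimal order for the Orlicz-Petty projection inequality, and list all extremal bodies. For every Orlicz function, the deficit controls the square of the volume distance from the ellipsoids and, if $n\geq 4$, the power $\frac{n+1}2$ of the Banach-Mazur distance; the optimal substitutes for $n=2,3$ are found as well.
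\end{abstract}

Petty's projection inequality is an affine invariant strengthening of the isoperimetric inequality, and it is the geometric core of the affine Sobolev inequality of G. Zhang \cite{Zha99}. It was extended by E. Lutwak, D. Yang, G. Zhang first to the $L_p$ setting \cite{LYZ00}, and then to the Orlicz setting \cite{LYZ10}. K.J. B\"or\"oczky \cite{Bor13} showed that the extremal bodies in the Orlicz version are ellipsoids, and that almost extremal bodies are close to ellipsoids. Here we determine how close they have to be.

Let $n\geq 2$. We denote the origin by $o$, the Euclidean norm by $|\cdot|$, the unit ball by $B^n$, and volume by $V$, and we put $\kappa_n=V(B^n)$. The convex bodies with $o$ in their interior form the class $\Ko$. A body $K\in\Ko$ has support function $h_K$, radial function $\varrho_K$ and surface area measure $S_K$. Its cone volume measure $dV_K=h_K\,dS_K/(nV(K))$ has total mass one.

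Let $\mathcal{C}$ consist of the convex functions $\varphi:\R\to[0,\infty)$ with $\varphi(0)=0$ for which $\tilde\varphi(t)=\varphi(t)+\varphi(-t)$ is positive if $t\neq0$. For $\varphi\in\mathcal{C}$, the polar Orlicz projection body of $K\in\Ko$ is
\begin{equation}
\label{def}
\Pi^*_\varphi K=\{y\in\R^n:\,F_K(y)\leq 1\},\qquad
F_K(y)=\int_{S^{n-1}}\varphi\left(\frac{y\cdot w}{h_K(w)}\right)dV_K(w).
\end{equation}
By \cite{LYZ10}, it belongs to $\Ko$, and $\Pi^*_\varphi\Phi K=\Phi\Pi^*_\varphi K$ for $\Phi\in{\rm GL}(n)$. We define $r_\varphi>0$ by $\Pi^*_\varphi B^n=r_\varphi B^n$, and study the ${\rm GL}(n)$ invariant deficit
$$
D_\varphi(K)=1-\frac{V(\Pi^*_\varphi K)/V(K)}{V(\Pi^*_\varphi B^n)/V(B^n)}.
$$

\begin{theo}[Lutwak, Yang, Zhang]
If $\varphi\in\mathcal{C}$ and $K\in\Ko$, then $D_\varphi(K)\geq0$.
\end{theo}

We measure the distance from the ellipsoids in three ways. The Banach-Mazur distance $\delta_{\rm BM}(K,B^n)$ is the least $\lambda\geq 0$ such that $E\subset K-z\subset e^\lambda E$ for some ellipsoid $E$ and $z\in\R^n$. It is at most $\ln n$ by John's theorem. Requiring that $z=o$ and that $E$ be $o$-symmetric, and taking the minimum of the resulting number and $1$, we obtain $\delta_{\rm EL}(K)$. Finally, $\delta_{\rm vol}(K)$ is the infimum of $V(K\triangle E)/V(K)$ over the ellipsoids $E$ with $V(E)=V(K)$.

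\begin{theo}[B\"or\"oczky]
\label{old}
For $\varphi\in\mathcal{C}$, $K\in\Ko$ and $\delta=\delta_{\rm BM}(K,B^n)$, we have $D_\varphi(K)\geq\gamma\,\delta^{840n}\tilde\varphi(\delta^{840})$ with $\gamma=\gamma(n,\varphi)>0$.
\end{theo}

As far as we know, Theorem~\ref{old} has not been improved; the recent paper of F. Mar\'{\i}n Sola \cite{Mar26} still relies on it. To state our main result, let $\Omega_n(0)=0$, and for $\delta>0$, let
$$
\Omega_n(\delta)=\left\{
\begin{array}{ll}
\delta^2&\mbox{if $n=2$},\\
\delta^2/\ln(e+\delta^{-1})&\mbox{if $n=3$},\\
\delta^{\frac{n+1}2}&\mbox{if $n\geq4$}.
\end{array}\right.
$$
These are the orders found by B. Fuglede \cite{Fug89} for the isoperimetric inequality.

\begin{theo}
\label{main}
For any $n\geq2$ and $\varphi\in\mathcal{C}$, there is $\gamma=\gamma(n,\varphi)>0$ such that every $K\in\Ko$ satisfies
$$
D_\varphi(K)\geq\gamma\,\Omega_n\big(\delta_{\rm BM}(K,B^n)\big)
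\qquad\mbox{and}\qquad
D_\varphi(K)\geq\gamma\,\delta_{\rm vol}(K)^2.
$$
\end{theo}

Both estimates are of optimal order for each individual $\varphi$, provided that
\begin{equation}
\label{reg}
\mbox{$n\geq3$, \ or \ $n=2$ and $\varphi'$ is Lipschitz near $\pm r_\varphi$.}
\end{equation}
This is shown by $o$-symmetric examples in Section~\ref{secexamples}. The factor $\gamma$ has to depend on $\varphi$, because for $\varphi(t)=|t|^p$ the deficit of any $o$-symmetric body tends to zero as $p\to\infty$. We do not determine the size of $\gamma$.

For $\varphi(t)=|t|$, we have $\Pi^*_\varphi K=\frac{nV(K)}2\,\Pi^*K$, where $\Pi^*K$ is the classical polar projection body. This gives the following.

\begin{coro}
Any convex body $K$ in $\R^n$ satisfies
$$
V(\Pi^*K)V(K)^{n-1}\leq\big(1-\gamma\,\Omega_n(\delta)\big)(\kappa_n/\kappa_{n-1})^n,
$$
where $\delta=\delta_{\rm BM}(K,B^n)$ and $\gamma=\gamma(n)>0$.
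\end{coro}

The earlier exponents here were of order $n^3$ in G. Ambrus, K.J. B\"or\"oczky \cite{AmB14}, and $1680n$ in \cite{Bor13}. An example in \cite{Bor13} shows that no exponent below $\frac{n+1}2$ is possible. Thus that example gives the true order exactly when $n\geq4$.

Whether the deficit also controls the position of the origin depends on
$$
b_\varphi=\sup\{b\geq0:\,\mbox{$\varphi$ is linear on $[-b,0]$ and on $[0,b]$}\}\in[0,\infty].
$$

\begin{theo}
\label{centred}
If $\varphi\in\mathcal{C}$ and $b_\varphi<r_\varphi$, then $D_\varphi(K)\geq\gamma\,\Omega_n(\delta_{\rm EL}(K))$ for all $K\in\Ko$, where $\gamma=\gamma(n,\varphi)>0$.
\end{theo}

The corresponding bound in \cite{Bor13} is $\gamma\,\delta^{2520n}\varphi(\delta^{2520})$, and it requires $\varphi$ to be even, with $\varphi''$ continuous and positive on $(0,\infty)$. For the $L_p$ projection body with $p>1$ and $n\geq4$, the exponent drops from $2520(n+p)$ to $\frac{n+1}2$. We also obtain the complete list of extremal bodies.

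\begin{theo}
\label{equality}
Let $\varphi\in\mathcal{C}$ and $K\in\Ko$. Then $D_\varphi(K)=0$ if and only if $K=\Phi(B^n+z)$, where $\Phi\in{\rm GL}(n)$, $|z|<1$, and either $z=o$ or $r_\varphi\leq(1-|z|)b_\varphi$.
\end{theo}

All these statements come from a comparison of the deficit with a Sobolev norm. Let $\sigma$ be the uniform probability measure on $S^{n-1}$, let $\|\cdot\|_p$ be the norm of $L^p(\sigma)$, and let $\|f\|_H^2=\|f\|_2^2+\|\nabla f\|_2^2$ for $f\in H^1(S^{n-1})$.

\begin{theo}
\label{sobolev}
For $\varphi\in\mathcal{C}$, there are $\gamma>0$ and $\eps_0\in(0,\frac14]$, depending on $n$ and $\varphi$, such that the following hold for $K\in\Ko$.
\begin{description}
\item[(i)] If $D_\varphi(K)<\gamma$, then some affine image $K'\in\Ko$ of $K$ satisfies
$$
\|\ln\varrho_{K'}\|_\infty\leq\eps_0\qquad\mbox{and}\qquad D_\varphi(K)\geq\gamma\,\|\ln\varrho_{K'}\|_H^2.
$$
If $b_\varphi<r_\varphi$, or if $K$ is $o$-symmetric, then $K'$ can be taken to be a linear image of $K$.
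\item[(ii)] If (\ref{reg}) holds and $\|\ln\varrho_K\|_\infty\leq\eps_0$, then $D_\varphi(K)\leq\gamma^{-1}\|\ln\varrho_K\|_H^2$.
\end{description}
\end{theo}

We give two applications beyond convex bodies. The first concerns the affine Sobolev inequality, extended to $BV(\R^n)$ by T. Wang \cite{Wan12}. Let $n'=\frac n{n-1}$. For $\psi\in BV(\R^n)$ with $\int|\psi|^{n'}=1$, let
$$
\Pi^*\psi=\{y\in\R^n:\,\mbox{$\frac12$}\,|y\cdot D\psi|(\R^n)\leq1\},\qquad
\delta_{\rm vol}(\psi)=\inf\int_{\R^n}|\psi-c\,{\bf 1}_E|^{n'},
$$
where the infimum is over $c\in\R$ and ellipsoids $E$ with $|c|^{n'}V(E)=1$.

\begin{coro}
\label{BV}
There is $\gamma=\gamma(n)>0$ such that every $\psi$ as above satisfies
$$
V(\Pi^*\psi)\leq\big(1-\gamma\,\delta_{\rm vol}(\psi)^2\big)(\kappa_n/\kappa_{n-1})^n,
$$
and the exponent $2$ is optimal.
\end{coro}

V.H. Nguyen \cite{Ngu16} deduced a non-sharp stability estimate for this inequality from \cite{Bor13}, and R.L. Frank, Y. Li, D. Yang \cite{FLY26} list the optimal exponent as an open problem. For characteristic functions, Corollary~\ref{BV} is a quantitative Petty projection inequality for sets of finite perimeter.

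The second application is to the $L_p$ Busemann-Petty centroid inequality of \cite{LYZ00}. For $p\geq1$ and a star body $M$, the body $\Gamma_pM$ is given by $h_{\Gamma_pM}(w)^p=\frac{c_{n,p}}{V(M)}\int_M|y\cdot w|^p\,dy$, where $c_{n,p}$ is chosen so that $\Gamma_pB^n=B^n$.

\begin{coro}
\label{BP}
There is $\gamma=\gamma(n,p)>0$ such that every star body $M$ satisfies
$$
V(\Gamma_pM)\geq\big(1+\gamma\,\delta_{\rm vol}(M)^2\big)V(M),
$$
and the exponent $2$ is optimal.
\end{coro}

Earlier estimates, for convex bodies and the Banach-Mazur distance, are found in \cite{AmB14,Ngu16} and M.N. Ivaki \cite{Iva16} if $p=1$. For $p\geq1$ and $o$-symmetric convex bodies, \cite{Mar26} gives the exponent $840(n+p)$.

Following the strategy of B. Fuglede \cite{Fug89}, we expand the deficit to second order at the ball, and use spherical harmonics. Local arguments of this type were applied to the projection body operator by C. Saroglou, A. Zvavitch \cite{SaZ17}, and to the affine $L_p$ Sobolev inequality with $p\geq2$ by S. Fan, G.-D. Li, J. Zhang \cite{FLZ26} and in \cite{FLY26}. We need two new ingredients. One is an expansion that remains valid when $\varphi''$ is only a measure and $\partial K$ is not smooth. The other is a completion of squares which proves the positivity of the second variation for all $\varphi$ at once. This is Proposition~\ref{gap}, whose proof is postponed to Section~\ref{secgap}. To pass from local to global, we run a continuous symmetrization until it first comes near the ball. This device was used by M. Christ \cite{Chr17} and by J. Dolbeault, M.J. Esteban, A. Figalli, R.L. Frank, M. Loss \cite{DEFFL}, and a related step occurs in \cite{Bor13}. We do not use Theorem~\ref{old}.

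\section{Radial functions and symmetrization}

Our references for standard facts are R. Schneider \cite{Sch14} on convex bodies, and H. Groemer \cite{Gro96} on spherical harmonics. We write $f_k$ for the component of degree $k$ of a function $f$ on $S^{n-1}$. With $\lambda_k=k(k+n-2)$, we have $\|f\|_H^2=\sum_k(1+\lambda_k)\|f_k\|_2^2$.

If $K\in\Ko$, then $f=\ln\varrho_K$ is Lipschitz, and $V(K)=\kappa_n\int e^{nf}d\sigma$. For almost all $u\in S^{n-1}$, the exterior unit normal $w$ at $\varrho_K(u)u$ satisfies
\begin{equation}
\label{normal}
w=\frac{u-\nabla f(u)}{\sqrt{1+|\nabla f(u)|^2}},\qquad
h_K(w)=\frac{e^{f(u)}}{\sqrt{1+|\nabla f(u)|^2}}.
\end{equation}
The map $u\mapsto w$ carries the probability measure proportional to $e^{nf}d\sigma$ to $V_K$. Hence
\begin{equation}
\label{radial}
F_K(y)=\frac{\int\varphi\big(e^{-f(u)}\,y\cdot(u-\nabla f(u))\big)e^{nf(u)}\,d\sigma(u)}{\int e^{nf}\,d\sigma}.
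\end{equation}

The next lemma is essentially contained in \cite{Fug89}.

\begin{lemma}
\label{interpol}
Let $K\in\Ko$, $f=\ln\varrho_K$ and $\eps=\|f\|_\infty\leq\frac14$. Then $|\nabla f|\leq3\sqrt\eps$ almost everywhere, and $\|f\|_H^2\geq c\,\Omega_n(\eps)$ where $c=c(n)>0$.
\end{lemma}
\proof Since $h_K\geq e^{-\eps}$, (\ref{normal}) gives $|\nabla f|^2\leq e^{4\eps}-1\leq9\eps$.

Let $\eps>0$, choose $u_0$ and a sign with $\pm f(u_0)=\eps$, and let $m(\theta)$ be the mean of $\pm f$ over the points at geodesic distance $\theta$ from $u_0$. Then $m(\theta_0)\geq\eps/2$ for $\theta_0=\sqrt\eps/6$. If $m\geq\eps/4$ on $[\frac12,1]$, then already $\|f\|_2^2\geq c\,\eps^2\geq c\,\Omega_n(\eps)$. Otherwise, with $C=C(n)$,
$$
\frac{\eps^2}{16}\leq\Big(\int_{\theta_0}^1|m'|\Big)^2\leq
\int_{\theta_0}^1m'(\theta)^2\sin^{n-2}\theta\,d\theta\int_{\theta_0}^1\frac{d\theta}{\sin^{n-2}\theta}
\leq C\,\|\nabla f\|_2^2\cdot\frac{\eps^2}{\Omega_n(\eps)}.
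$$
\theend

For $K\in\Ko$, consider the positive definite matrix $A_K=\frac{n+2}{\kappa_n}\int_Kyy^T\,dy$. We call $K$ normalized if $A_K$ is the identity, as it is for $B^n$. The linear image
$$
\widehat K=(\det A_K)^{\frac1{2n+4}}A_K^{-1/2}K
$$
is normalized, and depends continuously on $K$. If $K$ is normalized and $f=\ln\varrho_K$, then polar coordinates show that $e^{(n+2)f}-1$ is orthogonal to all quadratic forms, that is, to the harmonics of degrees $0$ and $2$. Similarly, if the centroid of $K$ is $o$, then $e^{(n+1)f}-1$ is orthogonal to the harmonics of degree $1$. If $\|f\|_\infty\leq\frac14$, then in these two cases we obtain, respectively,
\begin{equation}
\label{lowmodes}
\|f_0+f_2\|_H\leq C(n)\|f\|_2^2\qquad\mbox{and}\qquad\|f_1\|_H\leq C(n)\|f\|_2^2.
\end{equation}

The following lemma is obtained by applying the Steiner symmetrization argument of \cite{LYZ10} along a parallel chord movement, a tool used for centroid bodies by S. Campi, P. Gronchi \cite{CaG02}.

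\begin{lemma}
\label{path}
Let $\varphi\in\mathcal{C}$ and $K\in\Ko$. There are continuous paths in $\Ko$ that start at $K$, end arbitrarily close to the $o$-symmetric ball of volume $V(K)$, and consist of bodies $M$ with $D_\varphi(M)\leq D_\varphi(K)$.
\end{lemma}
\proof Finitely many Steiner symmetrizations in hyperplanes through $o$ bring $K$ arbitrarily close to that ball. So it is enough to join $K$ to its Steiner symmetral in $v^\bot$ for $v\in S^{n-1}$. Let $X$ be the projection of $K$ onto $v^\bot$, and write
$$
K=\{z+\tau v:\,z\in X,\ -q(z)\leq\tau\leq p(z)\}
$$
with concave $p$ and $q$. For $s\in[0,1]$, define $K_s\in\Ko$ in the same way using $p_s=(1-s)p+sq$ and $q_s=(1-s)q+sp$. The chords move with bounded speed, so $K_s$ is continuous in $s$. Moreover $V(K_s)=V(K)$, the body $K_{1/2}$ is the Steiner symmetral, and $K_1$ is the mirror image of $K$.

Put $p^\sharp(z)=p(z)-z\cdot\nabla p(z)\geq p(o)>0$, and similarly for $p_s$ and $q_s$. The function $\Psi(\alpha,\beta)=\beta\varphi(\alpha/\beta)$ is convex on $\R\times(0,\infty)$. Writing the integral in (\ref{def}) as an integral over $\partial K_s$, we get for $y\in v^\bot$ that
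\begin{multline*}
nV(K)F_{K_s}(y+\tau v)\\
=\int_X\Big[\Psi(\tau-y\cdot\nabla p_s,\,p_s^\sharp)+\Psi(-\tau-y\cdot\nabla q_s,\,q_s^\sharp)\Big]dz+c(y).
\end{multline*}
Here $c(y)$ comes from the part of $\partial K_s$ above the relative boundary of $X$. It does not depend on $s$ or $\tau$, because this part consists of chords of length $p+q$, and its normals are almost everywhere those of $X$ in $v^\bot$.

Hence $F_{K_s}(y+\tau v)$ is convex in $(s,\tau)$. If $[\tau_1,\tau_2]$ is the chord of $\Pi^*_\varphi K$ above $y$, then $[-\tau_2,-\tau_1]$ is that of $\Pi^*_\varphi K_1$. So the chord of $\Pi^*_\varphi K_s$ contains the segment $(1-s)[\tau_1,\tau_2]+s[-\tau_2,-\tau_1]$, which has the same length. Thus $V(\Pi^*_\varphi K_s)\geq V(\Pi^*_\varphi K)$.
\theend

\section{Expanding the deficit near the unit ball}
\label{secexpansion}

Replacing $\varphi(t)$ by $\varphi(r_\varphi t)$ changes neither $D_\varphi$ nor $b_\varphi/r_\varphi$. From now on we assume that $r_\varphi=1$. Implied constants in $O(\cdot)$ depend on $n$ and $\varphi$.

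Let $x$ and $u$ be independent points with distribution $\sigma$, and let $t=x\cdot u$. We write $\E_x$, $\E_u$ and $\E$ for the mean in $x$, in $u$, and in both. Even if one of the points is fixed, $t$ has the density $\omega(t)=c_n(1-t^2)^{\frac{n-3}2}$ on $(-1,1)$. For $\tau\in(-1,1)$, the symbol $\E^\tau$ stands for the mean when $(u,\xi)$ is a uniformly distributed orthonormal pair and
\begin{equation}
\label{meridian}
x=\tau u+\sqrt{1-\tau^2}\,\xi.
\end{equation}
In this case, too, each of $x$ and $u$ has distribution $\sigma$.

Let $\varphi'$ be the right derivative of $\varphi$, and let $\mu=\varphi''$, a locally finite non-negative measure. We have $\E\varphi(t)=1$, and we define
$$
a=\E\,t\varphi'(t)\geq1,\qquad\chi(t)=t\varphi'(t)-\varphi(t)+1,
$$
so that $\E\chi(t)=a$. Since $((1-t^2)\omega)'=-(n-1)t\,\omega$, integration by parts shows that
\begin{equation}
\label{nu}
d\nu(\tau)=\frac{(1-\tau^2)\,\omega(\tau)}{(n-1)a}\,d\mu(\tau)
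\end{equation}
is a probability measure on $(-1,1)$.

For $f\in H^1(S^{n-1})$, $g\in L^2(\sigma)$ and a compact interval $I\subset(-1,1)$, let
\begin{align*}
\cT f(x)&=\frac1a\,\E_u\Big[n\chi(t)f(u)+\varphi'(t)\big(x\cdot\nabla f(u)-(n-1)tf(u)\big)\Big],\\
\Lambda&=t\big(g(x)-f(u)\big)-x\cdot\nabla f(u),\\
J_I(f,g)&=(n-1)\int_I\frac{\E^\tau\Lambda^2}{1-\tau^2}\,d\nu(\tau),\\
Q(f,g)&=-(n-1)\|f\|_2^2-(n+1)\|g\|_2^2+\frac{2n}a\,\E\big[\chi(t)f(u)g(x)\big],
\end{align*}
and let $Q_I=Q+J_I$. The operator $\cT:H^1\to L^2$ is bounded, and $Q$ and $J_I$ are bounded quadratic forms on $H^1\times L^2$. We will see that $\cT$ is the linearization of $\Pi^*_\varphi$, and that $Q_I$ bounds the second variation of the deficit from below.

\begin{prop}
\label{gap}
There are a compact interval $I\subset(-1,1)$ and $c>0$, depending on $n$ and $\varphi$, with the following property. Let $f\in H^1(S^{n-1})$ satisfy $f_0=f_2=0$, and in the case $b_\varphi\geq1$ also $f_1=0$. Then $Q_I(f,\cT f)\geq c\,\|f\|_H^2$.
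\end{prop}

We prove this in Section~\ref{secgap}. For the rest of the present section, let $K\in\Ko$, and
$$
L=\Pi^*_\varphi K,\quad f=\ln\varrho_K,\quad g=\ln\varrho_L,\quad\eps=\|f\|_\infty,\quad N=\|f\|_H,
$$
where $\eps$ is sufficiently small. Lemma~\ref{interpol} gives $N=O(\sqrt\eps)$. As $\varphi$ is locally Lipschitz, (\ref{radial}) yields $F_K(y)=F_{B^n}(y)+O(N)$ for $|y|\leq2$. By convexity, $F_{B^n}(y)\leq|y|$ if $|y|\leq1$, and $F_{B^n}(y)\geq|y|$ if $|y|\geq1$. From this, and from Lemma~\ref{interpol} applied to $L$, we deduce
\begin{equation}
\label{gsmall}
\|g\|_\infty=O(N),\qquad\|\nabla g\|_\infty=O(\eps^{1/4}).
\end{equation}

Below, $f$ is always evaluated at $u$, and $g$ at $x$. Let
$$
T=e^{g-f}(t-x\cdot\nabla f),\qquad\Delta=T-t,\qquad\Theta(u)=|f(u)|+|\nabla f(u)|+N.
$$
Then
\begin{equation}
\label{Theta}
\Theta=O(\sqrt\eps),\qquad\E\Theta^2=O(N^2),\qquad\Delta=O(\Theta),\qquad\Delta=\Lambda+O(\Theta^2).
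\end{equation}
The Taylor remainder $\cR=\varphi(T)-\varphi(t)-\varphi'(t)\Delta$ satisfies $0\leq\cR=O(\Theta)$. Since $F_K=1$ on $\partial L$, (\ref{radial}) says that
\begin{equation}
\label{basic}
\E_u\Big[\big(\varphi(t)-1+\varphi'(t)\Delta+\cR\big)e^{nf}\Big]=0\qquad\mbox{for every $x\in S^{n-1}$}.
\end{equation}
Pointwise, $\cR$ need not be of second order in $\Delta$. Averaging in $x$ makes up for this.

\begin{lemma}
\label{remainder}
{\bf (i)} We have $\E_x\cR=O(\Theta^{3/2})$, and if (\ref{reg}) holds, then $\E_x\cR=O(\Theta^2)$.

\noindent{\bf (ii)} For any compact interval $I\subset(-1,1)$, we have
$$
\frac2a\,\E\cR\geq J_I(f,g)-O(\eps^{1/4}N^2),
$$
where the implied constant and the required smallness of $\eps$ also depend on $I$.
\end{lemma}
\proof We have $\cR=\int_{[-2,2]}B_\tau\,d\mu(\tau)$, where
$$
B_\tau=(T-\tau)_+\ \mbox{ if $t<\tau$},\qquad B_\tau=(\tau-T)_+\ \mbox{ if $t\geq\tau$}.
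$$
Here $0\leq B_\tau\leq|\Delta|=O(\Theta)$, and $B_\tau=0$ unless $|t-\tau|\leq|\Delta|$. Note that $\Theta$ does not depend on $x$. The integral of $\omega$ over an interval of length $\eta$ is $O(\sqrt\eta)$, and it is $O(\eta)$ if $n\geq3$. This proves (i), except for the second claim when $n=2$. In that case, (\ref{reg}) allows us to write $\mu=\mu_1+\mu_2$, where $\mu_1$ has bounded density, and $\mu_2$ vanishes near $\pm1$. Then $\int B_\tau\,d\mu_1=O(\Theta^2)$ pointwise, while $\omega$ is bounded near the support of $\mu_2$.

To prove (ii), fix $\tau\in I$ and an orthonormal pair $(u,\xi)$ such that $\nabla f(u)$ exists. We regard
$$
\Delta=(e^{g-f}-1)\,x\cdot u-e^{g-f}\,x\cdot\nabla f
$$
as a function of $t$ by setting $x=tu+\sqrt{1-t^2}\,\xi$. By (\ref{gsmall}), this function has Lipschitz constant $\ell=O(\eps^{1/4})$ on a fixed compact neighbourhood of $I$ in $(-1,1)$. Let $d=\Delta(\tau)=O(\sqrt\eps)$. For $0<y<|d|/(1+\ell)$, take $t=\tau-y$ if $d>0$, and $t=\tau+y$ if $d<0$. In both cases $B_\tau\geq|d|-(1+\ell)y$. Integrating in $y$, we obtain
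$$
\int_{-1}^1B_\tau\,\omega(t)\,dt\geq\big(1-O(\eps^{1/4})\big)\,\omega(\tau)\,\frac{\Delta(\tau)^2}2.
$$
We average over $(u,\xi)$, integrate over $I$ with respect to $\mu$, and discard the non-negative contribution of $\tau\notin I$. By (\ref{nu}), the result is
$$
\frac2a\,\E\cR\geq\big(1-O(\eps^{1/4})\big)(n-1)\int_I\frac{\E^\tau\Delta^2}{1-\tau^2}\,d\nu(\tau).
$$
Finally, (\ref{Theta}) gives $\E^\tau\Delta^2=\E^\tau\Lambda^2+O(\sqrt\eps N^2)$ and $J_I(f,g)=O(N^2)$.
\theend

\begin{lemma}
\label{expansion}
We have $\|g-\cT f\|_2=O(\eps^{1/8}N)$, and
\begin{equation}
\label{secondorder}
\frac{2V(K)}{n\kappa_n}\,D_\varphi(K)=Q(f,g)+\frac{2+O(\sqrt\eps)}a\,\E\cR+O(\sqrt\eps N^2).
\end{equation}
\end{lemma}
\proof Expanding (\ref{basic}) to first order, and using $\E_u\varphi(t)=1$, we find
$$
a\big(g(x)-\cT f(x)\big)=\E_u\big[n(\varphi(t)-1)f+\varphi'(t)\Lambda\big]=O(N^2+\E_u\cR).
$$
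As a function of $x$, the mean $\E_u\cR$ is $O(N)$ uniformly, and its $L^1$ norm is $O(\E\Theta^{3/2})=O(\eps^{1/4}N)$ by Lemma~\ref{remainder} (i). So its $L^2$ norm is $O(\eps^{1/8}N)$, and the first claim follows.

Next we multiply (\ref{basic}) by $e^{-g(x)}$, and average in $x$. We have
$$
\Delta\,e^{nf-g}=(t-x\cdot\nabla f)\,e^{(n-1)f}-t\,e^{nf-g},
$$
and $\E_x[\varphi'(t)\,x\cdot\nabla f]=0$ by symmetry, because $\nabla f(u)$ is orthogonal to $u$. This leads to the identity
$$
\E\big[\chi(t)e^{nf-g}\big]=a\,\E e^{(n-1)f}+\E\big[\cR\,e^{nf-g}\big].
$$
We expand the first two exponentials to second order. As $\E_x\chi(t)=\E_u\chi(t)=a$, we get
\begin{align*}
2(\E f-\E g)={}&-(2n-1)\|f\|_2^2-\|g\|_2^2+\frac{2n}a\,\E[\chi(t)fg]\\
&+\frac{2+O(\sqrt\eps)}a\,\E\cR+O(\sqrt\eps N^2).
\end{align*}
On the other hand, $V(K)D_\varphi(K)=V(K)-V(L)$, so the left hand side of (\ref{secondorder}) equals
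$$
\frac2n\,\E\big[e^{nf}-e^{ng}\big]=2(\E f-\E g)+n\|f\|_2^2-n\|g\|_2^2+O(\sqrt\eps N^2).
$$
The last two formulas give (\ref{secondorder}).
\theend

\section{Proofs of Theorems~\ref{main}, \ref{centred}, \ref{equality} and \ref{sobolev}}

We keep the normalization $r_\varphi=1$. If $b_\varphi\geq1$, let $\varphi_0\in\mathcal{C}$ be the positively homogeneous function that agrees with $\varphi$ on $[-1,1]$. Then $\varphi_0\leq\varphi$ and $r_{\varphi_0}=1$, and hence
\begin{equation}
\label{phi0}
\Pi^*_\varphi K\subset\Pi^*_{\varphi_0}K,\qquad D_\varphi(K)\geq D_{\varphi_0}(K).
\end{equation}
For $\varphi_0$, the function $h_K$ cancels in (\ref{def}). So $\Pi^*_{\varphi_0}K$ does not change if $K$ is translated within $\Ko$.

\medskip
\noindent{\it Proof of Theorem~\ref{sobolev}: } Part (ii) follows from (\ref{secondorder}) and Lemma~\ref{remainder} (i), since $Q(f,g)=O(N^2)$ by (\ref{gsmall}).

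For (i), we first consider a normalized $K$, whose centroid is $o$ in the case $b_\varphi\geq1$. We use the notation of Section~\ref{secexpansion}, with the interval $I$ of Proposition~\ref{gap}. Let $\bar f$ arise from $f$ by removing $f_0$ and $f_2$, and also $f_1$ if $b_\varphi\geq1$. By (\ref{lowmodes}) and Lemma~\ref{expansion},
$$
\|f-\bar f\|_H+\|g-\cT\bar f\|_2=O(\eps^{1/8}N).
$$
Therefore (\ref{secondorder}), Lemma~\ref{remainder} (ii) and Proposition~\ref{gap} imply
\begin{align*}
\frac{2V(K)}{n\kappa_n}\,D_\varphi(K)&\geq Q_I(f,g)-O(\eps^{1/4}N^2)\\
&\geq Q_I(\bar f,\cT\bar f)-O(\eps^{1/8}N^2)\geq\big(c-O(\eps^{1/8})\big)N^2.
\end{align*}
Thus there are $\eps_0\in(0,\frac14]$ and $\gamma_1>0$, depending on $n$ and $\varphi$, such that these bodies satisfy
\begin{equation}
\label{local}
D_\varphi(K)\geq\gamma_1\|\ln\varrho_K\|_H^2\qquad\mbox{whenever $\|\ln\varrho_K\|_\infty\leq\eps_0$}.
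\end{equation}

Now let $K\in\Ko$ be arbitrary.

\medskip
\noindent{\bf Case 1 } $b_\varphi<1$.

The function $\Xi(M)=\|\ln\varrho_{\widehat M}\|_\infty$ is continuous on $\Ko$, and vanishes on $o$-symmetric balls. If $\Xi(K)>\eps_0$, then Lemma~\ref{path} provides a body $M$ with $\Xi(M)=\eps_0$ and $D_\varphi(M)\leq D_\varphi(K)$. From (\ref{local}) and Lemma~\ref{interpol}, we get
$$
D_\varphi(K)\geq D_\varphi(\widehat M)\geq\gamma_1c(n)\,\Omega_n(\eps_0)=:\gamma_2.
$$
Hence $D_\varphi(K)<\gamma_2$ forces $\Xi(K)\leq\eps_0$, and then (\ref{local}) proves (i) with $K'=\widehat K$.

\medskip
\noindent{\bf Case 2 } $b_\varphi\geq1$.

By (\ref{phi0}), we may assume that $\varphi=\varphi_0$, and so the deficit is translation invariant. The centroid $z_M$ of $M$ depends continuously on $M$. We repeat the argument of Case 1 with $\Xi(M-z_M)$ in place of $\Xi(M)$, and obtain (i) with $K'=\widehat{K-z_K}$. If $K$ is $o$-symmetric, then $z_K=o$.
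\theend

\noindent{\it Proof of Theorems~\ref{main} and \ref{centred}: } All three distances are bounded in terms of $n$, so we may assume that Theorem~\ref{sobolev} (i) applies. Let $f=\ln\varrho_{K'}$ and $\eps=\|f\|_\infty$. Then $\delta_{\rm BM}(K,B^n)\leq2\eps$, and if $b_\varphi<1$, also $\delta_{\rm EL}(K)\leq2\eps$. The function $\Omega_n$ is increasing, and Lemma~\ref{interpol} gives
$$
\Omega_n(2\eps)=O(\Omega_n(\eps))=O(\|f\|_H^2)=O(D_\varphi(K)).
$$
Comparing $K'$ with the $o$-symmetric ball of the same volume, we also have
\begin{equation}
\label{volL2}
\delta_{\rm vol}(K')\leq2V(K'\triangle B^n)/V(K')=O(\|f\|_2).
\end{equation}
Since $\delta_{\rm vol}(K)=\delta_{\rm vol}(K')$, the proof is complete.
\theend

\noindent{\it Proof of Theorem~\ref{equality}: } If $b_\varphi<1$, then the claim follows from Theorem~\ref{centred}. Let $b_\varphi\geq1$. By Theorem~\ref{main} and linear invariance, it is enough to consider $K=B^n+z$ with $|z|<1$. Here $\Pi^*_{\varphi_0}K=B^n$. So by (\ref{phi0}), the deficit vanishes if and only if $\varphi$ and $\varphi_0$ give the same value of $F_K(x)$ for all $x\in S^{n-1}$. As $V_K$ has full support, this means that $\varphi=\varphi_0$ at all numbers $x\cdot w/(1+z\cdot w)$ with $x,w\in S^{n-1}$. These numbers fill the closed interval with endpoints $\pm1/(1-|z|)$. Hence the condition is $1\leq(1-|z|)b_\varphi$.
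\theend

\section{Examples showing optimality}
\label{secexamples}

Assume (\ref{reg}), and let $s>0$ be small. In each example $K$ is $o$-symmetric, $f=\ln\varrho_K$, and $D_\varphi(K)=O(\|f\|_H^2)$ by Theorem~\ref{sobolev} (ii). The letter $c$ stands for positive constants depending on $n$.

We need a lower bound for $\delta=\delta_{\rm BM}(K,B^n)$. Let $e_1,e_2$ be the first two coordinate vectors, let $v_j=\cos\frac{j\pi}4\,e_1+\sin\frac{j\pi}4\,e_2$, and let $\mathcal{L}(h)=\sum_{j=0}^3(-1)^jh(v_j)$. Then $\mathcal{L}$ vanishes on quadratic forms. Since $K$ is $o$-symmetric, some $o$-symmetric ellipsoid $E$ satisfies $E\subset K\subset e^\delta E$, and $\varrho_E^{-2}$ is a quadratic form. For $K$ near $B^n$, it follows that
\begin{equation}
\label{fourpoint}
\delta\geq c\,|\mathcal{L}(e^{-2f})|.
\end{equation}

\noindent{\bf Example 1 } For $n\geq4$, we take the body used in \cite{Bor13}, the convex hull of $B^n$ and $\pm(1+s)e_1$. Here $f$ vanishes outside two caps of radius $O(\sqrt s)$, and $|f|+|\nabla f|=O(\sqrt s)$. Thus $\|f\|_H^2=O(s^{\frac{n+1}2})$, while $\delta\geq cs$ by (\ref{fourpoint}).

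\medskip
\noindent{\bf Example 2 } For $n=3$, let $\theta$ be the angle between $u$ and $e_1$, and let
$$
f=-\frac s6\,\ln(s+\sin^2\theta).
$$
The derivatives in $\theta$ satisfy $|f'|\leq s\sin\theta/(s+\sin^2\theta)$ and $|f''|\leq1$. Hence $1+f'^2-f''\geq0$, so the meridian curve is convex, and therefore so is $K$. We have $\|f\|_H^2=O(s^2\ln\frac1s)$, while $\delta\geq cs\ln\frac1s$ by (\ref{fourpoint}).

\medskip
\noindent{\bf Example 3 } For any $n\geq2$, let $f=sY$ with $Y(u)={\rm Re}\,(u_1+iu_2)^4$. Then $K$ is convex for small $s$, we have $\|f\|_H^2=O(s^2)$, and $\delta\geq cs$ by (\ref{fourpoint}). We claim that
\begin{equation}
\label{volfar}
V(K\triangle E)\geq cs\qquad\mbox{for every ellipsoid $E$}.
\end{equation}
We may assume that $V(K\triangle E)\leq s$. Then $V(B^n\triangle E)=O(s)$, and so $\eta=\|\varrho_E-1\|_\infty$ is small. We have $\varrho_E=1+Z+O(\eta^2)$ for a polynomial $Z$ of degree at most two. All norms on the restrictions of such polynomials to $S^{n-1}$ are equivalent, and hence $\eta=O(\|\varrho_E-1\|_1)=O(s)$. As $Y$ is orthogonal to $1+Z$, we get $\int(\varrho_K-\varrho_E)Y\,d\sigma=s\|Y\|_2^2+O(s^2)$, which proves (\ref{volfar}).

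\medskip
Examples 1, 2 and 3 give $D_\varphi(K)=O(\Omega_n(\delta))$ for $n\geq4$, $n=3$ and $n=2$, respectively. Example 3 gives $D_\varphi(K)=O(\delta_{\rm vol}(K)^2)$ in all dimensions. So the orders in Theorems~\ref{main} and \ref{centred} are optimal.

The hypothesis of Theorem~\ref{centred} cannot be relaxed to $b_\varphi\leq r_\varphi$. Indeed, if $b_\varphi=r_\varphi=1$, and $\eta$ is the maximum of $\varphi(t)-\varphi_0(t)$ for $|t|\leq1/(1-|z|)$, then $(1-\eta)B^n\subset\Pi^*_\varphi(B^n+z)$ for small $z$. For suitable $\varphi$, this $\eta$ tends to zero faster than any power of $|z|$.

\section{Proofs of Corollaries~\ref{BV} and \ref{BP}}

The first deduction combines an affine and an anisotropic stability estimate, as in \cite{Ngu16}. The second is the class reduction of E. Lutwak \cite{Lut86}, which was used for stability in \cite{Ngu16,Mar26}.

\medskip
\noindent{\it Proof of Corollary~\ref{BV}: } Write $D\psi=\zeta\,|D\psi|$ with $|\zeta|=1$. A. Figalli, F. Maggi, A. Pratelli \cite{FMP13} proved that if $K$ is an $o$-symmetric convex body and $\int|\psi|^{n'}=1$, then
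\begin{equation}
\label{FMP}
\int_{\R^n}h_K(\zeta)\,d|D\psi|\geq nV(K)^{1/n}\big(1+c(n)\alpha^2\big).
\end{equation}
Here $c(n)>0$, and $\alpha$ is the infimum of $\int|\psi-b\,{\bf 1}_{K_1}|^{n'}$ over $b\in\R$ and homothetic copies $K_1$ of $K$ with $|b|^{n'}V(K_1)=1$.

The image of $|D\psi|$ under $\zeta$ is not concentrated on a great subsphere, since otherwise $\psi$ would be constant in some direction. By Minkowski's existence theorem, the even part of this image is $S_K$ for an $o$-symmetric convex body $K$. Then $\Pi^*\psi=\Pi^*K$, and the left hand side of (\ref{FMP}) is $nV(K)$. Thus $V(K)^{n-1}\geq(1+c(n)\alpha^2)^n$, and Theorem~\ref{main} for $\varphi(t)=|t|$ gives
$$
V(\Pi^*\psi)\leq\frac{1-\gamma\,\delta_{\rm vol}(K)^2}{(1+c(n)\alpha^2)^n}\,(\kappa_n/\kappa_{n-1})^n.
$$
The triangle inequality in $L^{n'}$ yields $\alpha\leq4$ and $\delta_{\rm vol}(\psi)\leq2(\alpha+\delta_{\rm vol}(K))$, which proves the estimate.

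If $\psi$ is the normalized characteristic function of the body $K$ of Example~3, then each integral in the definition of $\delta_{\rm vol}(\psi)$ is at least $\frac{V(K\setminus E)}{V(K)}+\frac{V(E\setminus K)}{V(E)}$. So (\ref{volfar}) shows that the exponent is optimal.
\theend

\noindent{\it Proof of Corollary~\ref{BP}: } Let $\varphi$ be the multiple of $|t|^p$ with $r_\varphi=1$, let $K=\Gamma_pM$, and let $L=\Pi^*_\varphi K$. Then $F_K(y)=\|y\|_L^p$, where $\|\cdot\|_L$ is the gauge of $L$, and $h_K(w)^p=\frac{n+p}{nV(M)}\int_M\varphi(y\cdot w)\,dy$. By Fubini's theorem,
$$
\int_M\|y\|_L^p\,dy=\frac n{n+p}\,V(M).
$$
Choose $s>0$ so that $L_1=sL$ has volume $V(M)$, and let $\alpha=V(M\triangle L_1)/V(M)$. Since $\int_{L_1}\|y\|_{L_1}^p\,dy=\frac n{n+p}V(M)$, we obtain
$$
\frac n{n+p}\,(s^{-p}-1)V(M)=\int_{M\triangle L_1}\big|\,\|y\|_{L_1}^p-1\big|\,dy\geq c\,\alpha^2V(M)
$$
with $c=c(n,p)>0$. For the last step, note that if $\eta\leq\frac12$, then the integrand is at most $\eta$ only on a set of volume $O(\eta)V(M)$, and take $\eta$ to be a small multiple of $\alpha$. Consequently, with $c'=c'(n,p)>0$,
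$$
\frac{V(K)}{V(M)}=\frac{s^{-n}}{1-D_\varphi(K)}\geq1+c'\alpha^2+D_\varphi(K).
$$
As $\delta_{\rm vol}(M)\leq\alpha+\delta_{\rm vol}(L)$, it remains to show that $\delta_{\rm vol}(L)^2=O(D_\varphi(K))$. We may assume that Theorem~\ref{sobolev} (i) applies. Since $K$ is $o$-symmetric, $K'$ is a linear image of $K$, and so $\Pi^*_\varphi K'$ is a linear image of $L$. Now (\ref{gsmall}), and (\ref{volL2}) applied to $\Pi^*_\varphi K'$, give $\delta_{\rm vol}(L)=O(\|\ln\varrho_{K'}\|_H)$, as required.

Finally, let $M$ run through the bodies of Example~3, with the parameter ranging over a neighbourhood of zero. Then $h_{\Gamma_pM}^p$ is a spherical convolution of a smooth function, so it is jointly smooth in the direction and the parameter. Thus $V(\Gamma_pM)/V(M)$ is a smooth function of the parameter, with minimum $1$ at zero. Together with (\ref{volfar}), this shows that the exponent is optimal.
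\theend

\section{Positivity of the second variation}
\label{secgap}

This section is devoted to Proposition~\ref{gap}. We write $\langle h\rangle=\int h\,d\nu$ for the probability measure $\nu$ in (\ref{nu}).

Fix $k\geq1$ and a spherical harmonic $Y$ of degree $k$ with $\|Y\|_2=1$. Let $\lambda=\lambda_k$, and let $P$ be the Legendre polynomial of dimension $n$ and degree $k$, so that $P(1)=1$. We use the following standard facts (see \cite{Gro96} and G. Szeg\H{o} \cite[Section 4.7]{Sze75}). The mean of $Y$ over $\{u\in S^{n-1}:\,u\cdot x=t\}$ is $P(t)Y(x)$, and
\begin{equation}
\label{ODE}
(1-t^2)P''=(n-1)tP'-\lambda P,\quad\mbox{that is,}\quad\big((1-t^2)\omega P'\big)'=-\lambda\omega P.
\end{equation}
On $[-1,1]$, both $P$ and
$$
R(t)=\frac{n-1}\lambda\,tP'(t)
$$
are at most $1$ in absolute value. If $k\geq2$, then $tP'-kP=\frac{k(k-1)}{n-1}\,G$, where $G$ is the Legendre polynomial of dimension $n+2$ and degree $k-2$. Equivalently,
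\begin{equation}
\label{contiguous}
(k+n-2)R-(n-1)P=(k-1)G.
\end{equation}
If $k\geq3$, then $|G|<1$ on $(-1,1)$.

\begin{lemma}
\label{eigen}
We have $\E[\chi(t)P(t)]=a\langle R\rangle$, and $\cT Y=\beta Y$ where
\begin{equation}
\label{beta}
\beta=n\langle R\rangle-(n-1)\langle P\rangle.
\end{equation}
In particular, $|\beta|\leq2n-1$.
\end{lemma}
\proof No boundary terms arise in the integrations by parts below, because $(1-t^2)\omega$ vanishes at $\pm1$. Since $d\chi=t\,d\mu$, (\ref{ODE}) and (\ref{nu}) give
$$
\int_{-1}^1\chi P\omega\,dt=\frac1\lambda\int_{(-1,1)}tP'\,(1-t^2)\omega\,d\mu=a\langle R\rangle.
$$
If $\theta$ is the geodesic distance of $u$ from $x$, then $x\cdot\nabla Y(u)=-\sin\theta\,\partial_\theta Y$. So the mean of $x\cdot\nabla Y(u)$ over $\{u\cdot x=t\}$ is $(1-t^2)P'(t)Y(x)$. Therefore
\begin{align*}
\E_u\big[\varphi'(t)\big(x\cdot\nabla Y(u)-(n-1)tY(u)\big)\big]
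&=Y(x)\int_{-1}^1\varphi'\cdot\big((1-t^2)\omega P\big)'\,dt\\
&=-(n-1)a\langle P\rangle Y(x).
\end{align*}
Adding $n\,\E_u[\chi(t)Y(u)]=na\langle R\rangle Y(x)$ proves (\ref{beta}).
\theend

Next we evaluate $Q_I(Y,\beta Y)$. Let $\tau=\cos\theta$ with $\theta\in(0,\pi)$. For the pair $(u,\xi)$ in (\ref{meridian}), let $y(\alpha)=Y(\cos\alpha\,u+\sin\alpha\,\xi)$, and put
$$
U=\beta y(\theta)-y(0),\qquad Z=\beta y'(\theta)-y'(0),\qquad W=U\cot\theta-y'(0).
$$
As $x\cdot\nabla Y(u)=y'(0)\sin\theta$, we have $\Lambda=W\sin\theta$. Thus Lemma~\ref{eigen} shows that $Q_I(Y,\cT Y)$ equals
\begin{equation}
\label{qk}
q_k(I)=-(n-1)-(n+1)\beta^2+2n\beta\langle R\rangle+(n-1)\int_I\E^\tau W^2\,d\nu(\tau).
\end{equation}
All the second moments that we need come from differentiating
$$
\E^\tau[y(\alpha_1)y(\alpha_2)]=p(\alpha_1-\alpha_2),\qquad p(\alpha)=P(\cos\alpha).
$$
In particular, $q_k(I)$ does not depend on the choice of $Y$. We find that $\E^\tau[y(\alpha)y'(\alpha)]=0$, and that $\E^\tau[y'(\theta)y(0)]=-\E^\tau[y(\theta)y'(0)]=p'(\theta)$. By (\ref{ODE}),
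\begin{align*}
(n-1)\E^\tau[y'(\alpha)^2]&=\lambda,\\
(n-1)\E^\tau[y'(\theta)y'(0)]&=-(n-1)p''(\theta)=S(\tau),
\end{align*}
where $S=\lambda\big((n-1)P-(n-2)R\big)$. It follows that $\E^\tau[UZ]=0$, and that
\begin{equation}
\label{moments}
(n-1)\E^\tau[WZ]=\lambda-\beta S(\tau),\qquad(n-1)\E^\tau Z^2=\lambda(1+\beta^2)-2\beta S(\tau).
\end{equation}

Let $q_k\in(-\infty,\infty]$ be the value of (\ref{qk}) for $I=(-1,1)$. By monotone convergence, $q_k(I)$ increases to $q_k$ as $I$ exhausts $(-1,1)$.

\begin{lemma}
\label{positive}
If $k\geq3$, then $q_k>0$. If $b_\varphi<1$, then also $q_1>0$.
\end{lemma}
\proof Let $k\geq3$, and let $m=k+n-2=\lambda/k$. We use the inequality $W^2\geq\frac2k\,WZ-\frac1{k^2}Z^2$. By (\ref{moments}), it gives
$$
(n-1)\E^\tau W^2\geq2m-\frac mk-\frac mk\,\beta^2-\frac{2m(k-1)}k\,\beta\big((n-1)P(\tau)-(n-2)R(\tau)\big).
$$
We substitute this into (\ref{qk}), and add
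$$
2(m+1)\beta\big(\beta-n\langle R\rangle+(n-1)\langle P\rangle\big),
$$
which is zero by (\ref{beta}). With $\rho=(2k+n-2)/k$, the coefficients in the resulting lower bound for $q_k$ are
\begin{align*}
\mbox{of $1$:}&\quad-(n-1)+2m-\frac mk=(k-1)\rho,\\
\mbox{of $\beta^2$:}&\quad-(n+1)-\frac mk+2(m+1)=(k-1)\rho,\\
\mbox{of $\beta\langle R\rangle$:}&\quad2n+\frac{2m(k-1)(n-2)}k-2n(m+1)=-2m\rho,\\
\mbox{of $\beta\langle P\rangle$:}&\quad-\frac{2m(k-1)(n-1)}k+2(n-1)(m+1)=2(n-1)\rho.
\end{align*}
In view of (\ref{contiguous}), we arrive at
$$
q_k\geq(k-1)\rho\,\big(1+\beta^2-2\beta\langle G\rangle\big)\geq(k-1)\rho\,\big(1-\langle G\rangle^2\big).
$$
This is positive, because $\nu$ is a probability measure on $(-1,1)$, where $|G|<1$.

If $k=1$, then $P(\tau)=R(\tau)=\tau$, $\beta=\langle\tau\rangle$ and $p(\alpha)=\cos\alpha$. Hence
$$
\E^\tau W^2=\frac{\tau^2}{1-\tau^2}\,(1+\beta^2-2\beta\tau)-2\beta\tau+1\geq\tau^2-2\beta\tau+1,
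$$
and (\ref{qk}) yields
$$
q_1\geq(n-1)\big(\langle\tau^2\rangle-\langle\tau\rangle^2\big).
$$
The support of $\mu$ contains $0$. Otherwise $\varphi$ would be linear and non-negative near $0$, and so would vanish there, contrary to $\varphi\in\mathcal{C}$. If $b_\varphi<1$, then the support contains another point of $(-1,1)$ as well. In that case $\nu$ is not a point mass, and $q_1>0$.
\theend

\noindent{\it Proof of Proposition~\ref{gap}: } Choose a compact interval $I_0\subset(-1,1)$ with $\nu(I_0)\geq\frac12$. We have $W^2\geq\frac12y'(0)^2-U^2\cot^2\theta$, and $\E^\tau U^2\leq(1+|\beta|)^2\leq4n^2$. Therefore
$$
q_k(I)\geq q_k(I_0)\geq\lambda_k/4-O(1)\qquad\mbox{for all $I\supset I_0$ and $k\geq1$}.
$$
Thus $q_k(I)\geq\lambda_k/8$ for $k\geq k_0$, where $k_0$ depends only on $n$ and $\varphi$. By Lemma~\ref{positive}, we can fix a compact interval $I$ with $I_0\subset I\subset(-1,1)$ such that $q_k(I)>0$ for $3\leq k<k_0$, and also for $k=1$ if $b_\varphi<1$. So there is $c>0$ such that $q_k(I)\geq c(1+\lambda_k)$ for every degree $k$ that may occur in $f$.

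Let $y$ and $\tilde y$ be defined as above from harmonics of different degrees. The mean value property gives $\E^\tau[y(\alpha_1)\tilde y(\alpha_2)]=0$ for all $\alpha_1,\alpha_2$, and hence the same holds for their derivatives. As $\cT$ preserves degrees, there are no cross terms in $Q_I(f,\cT f)$, and
$$
Q_I(f,\cT f)=\sum_kq_k(I)\|f_k\|_2^2\geq c\,\|f\|_H^2
$$
if $f$ is a finite sum of harmonics. The general case follows by continuity in $H^1$.
\theend

\end{document}
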